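\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}{\widehat}
\allowdisplaybreaks

\begin{document}
\begin{center}
{\bf Estimating the mean without knowing the variance,\\
at the price of a bounded number of observations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
{\sc Abstract :} We estimate the mean of a real random variable from $n$ independent copies, assuming only that its variance $v$ is finite. For every $n$ and every $\epsilon\in(0,1)$, we give an estimator that does not use $v$ and whose error on either side exceeds $\sqrt{v(\epsilon^{-2/n}-1)}$ with probability at most $\epsilon$. This is smaller than Catoni's bound, which requires $v$ to be known and $n>2\log(\epsilon^{-1})$. We then determine, up to an additive absolute constant, how many observations are needed to reach the accuracy $\eta\sqrt v$, for every $\eta>0$ and every $\epsilon$ below an absolute constant. The answer is read from the quantiles of Student's distribution, whether or not $v$ is known. We also show that it is no longer valid at moderate confidence levels.
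}

\section{Introduction}

Let $Y_1,\dots,Y_n$ be i.i.d.\ real random variables with mean $m$ and finite variance $v$. We will say that an estimator $\wh\theta$ has \emph{accuracy $\eta$ at level $\epsilon$} when, for every such sample distribution,
\begin{equation}\label{acc}
\P\bigl(\wh\theta>m+\eta\sqrt v\bigr)\le\epsilon
\qquad\text{and}\qquad
\P\bigl(\wh\theta<m-\eta\sqrt v\bigr)\le\epsilon .
\end{equation}
The main result of Catoni \cite[Proposition 2.4]{Cat} is that, when $v$ is known and $n>2\log(\epsilon^{-1})$, an M-estimator has accuracy
\begin{equation}\label{catoni}
\eta=\sqrt{\frac{2\log(\epsilon^{-1})}{n-2\log(\epsilon^{-1})}} .
\end{equation}
For an unknown variance, the same paper either loses a factor larger than two or assumes a bound on the kurtosis. Our purpose is to remove both hypotheses of \eqref{catoni}, and to find the best possible bound.

Our first result, Proposition \ref{propA}, is that the accuracy $\sqrt{\epsilon^{-2/n}-1}$ can be reached for all $n$ and $\epsilon$ with no information on $v$. The proof is short and the bound has no remainder term.

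This bound is still not optimal. For fixed $\epsilon$ it behaves like $\sqrt{2\log(\epsilon^{-1})/n}$, which is larger than the corresponding Gaussian quantile. The right benchmark turns out to be $t_n(\epsilon)/\sqrt n$, where $t_n(\epsilon)$ is the upper $\epsilon$-quantile of Student's distribution with $n$ degrees of freedom. Our second and main result, Proposition \ref{propC}, gives absolute constants $k$ and $\epsilon_0$ such that, for all $\epsilon\le\epsilon_0$ and $n>k$, a randomized estimator that does not use $v$ has accuracy
\[
t_{n-k}(\epsilon)/\sqrt{n-k}.
\]
No estimator does better than $t_{n+1}(\epsilon)/\sqrt{n+1}$, even when $v$ is known. Thus ignoring the variance costs at most $k+1$ observations. We will see that the restriction on $\epsilon$ cannot be removed.

Let us place these results among earlier ones. Devroye, Lerasle, Lugosi and Oliveira \cite{DLLO} showed that a sub-Gaussian estimator has to depend on $\epsilon$ when nothing is known about $v$. Lee and Valiant \cite{LV} obtained the accuracy $(1+o(1))\sqrt{2\log(\epsilon^{-1})/n}$ without knowing $v$, when $1\ll\log(\epsilon^{-1})\ll n$. Rubtsov \cite{Rub} gives a rate for this remainder and a multivariate version, in the same range. An M-estimator fitting the scale along with the location is studied in \cite{Scale}. Gupta, Hopkins and Price \cite{GHP} raised the question of sharp bounds when $n$ is of order $\log(\epsilon^{-1})$. For a \emph{known} variance bound, van Parys and Zwart \cite{PZ} reached the level $(1+\eta^2)^{-n/2}$ and proved that its exponential rate is optimal. Our first result is their bound without the knowledge of $v$. Our second result improves on it even when $v$ is known.

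We borrow several tools. Building estimators from tests goes back to Le Cam and Birg\'e \cite{Bir}. Lemma \ref{lemmax} was conjectured by Wang and Zhao \cite{WZ}, and proved by Ming, Ramdas, Shen, Wang and Waudby-Smith \cite{MRSWW} and by Zhu and Duchi \cite{ZD}. Lemma \ref{lemopp} is a dual form of Nishiyama's bound on the Hellinger distance \cite{Nis}. Statistics of the form $\text{const}+\sum_i y_iF_i$, where $F_i\ge0$ does not depend on $y_i$, are the leave-one-out certificates of \cite{ZD}. Ours imitate the solution of Stein's equation, and Lemma \ref{lemac} is akin to the concentration inequalities of Stein's method \cite{CGS}.

\section{An estimator that does not use the variance}

Let us fix $\eta>0$ and put
\[
c=(1+\eta^2)^{-1/2},\qquad \rho=\eta c=\sqrt{1-c^2},\qquad z=\rho\sqrt n .
\]
For real $\theta$ and $\lambda$, define the vector $y^{\theta,\lambda}\in[-1,\infty)^n$ by
\[
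y_i^{\theta,\lambda}=c^{-2}\bigl[1+\lambda(Y_i-\theta)\bigr]_+^2-1 .
\]
At $\lambda=(\theta-m)/[v+(\theta-m)^2]$, the expectation of $[1+\lambda(Y_i-\theta)]^2$ equals $v/[v+(\theta-m)^2]$. Consequently
\begin{equation}\label{null}
\begin{gathered}
\text{if }|\theta-m|>\eta\sqrt v,\text{ then }\E\,y_i^{\theta,\lambda}\le0\\
\text{for some rational $\lambda$ having the sign of }\theta-m .
\end{gathered}
\end{equation}
The unknown variance is now hidden in $\lambda$, and for each $\lambda$ there is a single linear constraint to test. For $y\in[-1,\infty)^n$, let
\[
M(t)=\prod_{i=1}^n(1+ty_i),\qquad L(y)=\log\Bigl[c^n\max_{0\le t\le1}M(t)\Bigr].
\]
Throughout the paper, a subscript on such a product, or on a quantity computed from it, means that the corresponding factors are left out.

\begin{lemma}[\cite{MRSWW,ZD}]\label{lemmax}
If the $y_i\ge-1$ are independent and $\E y_i\le0$, then $\P(\max_{[0,1]}M\ge x)\le1/x$ for all $x>0$.
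\end{lemma}
\begin{proof}
We give a continuous version of the argument of \cite{MRSWW}. Let $x>1$, and let $\tau$ be the first $t\in[0,1]$ where $M(t)\ge x$, or $\tau=1$ if there is none. Then
\begin{align*}
M(\tau)&=1+\int_0^1\sum_i y_iM_i(t)\,\one\bigl\{\max_{[0,t]}M<x\bigr\}\,dt\\
&\le1+\int_0^1\sum_i y_iM_i(t)\,\one\bigl\{\max_{[0,t]}M_i<x\bigr\}\,dt,
\end{align*}
because the first indicator is non-increasing in $y_i$ and equals the second when $y_i=0$. By independence, $\E M(\tau)\le1$.
\end{proof}

We say that $y$ and $y'$ are \emph{opposed} with weight $w\in(0,1)$ when, writing $\bar w=1-w$,
\[
\gamma_i:=c\Bigl(w\sqrt{1+y_i}+\bar w\sqrt{1+y_i'}\Bigr)\ge1,\qquad 1\le i\le n .
\]
If $\theta\le\theta'$ and $\lambda,\lambda'>0$, then $y^{\theta,\lambda}$ and $y^{\theta',-\lambda'}$ are opposed with weight $w=\lambda'/(\lambda+\lambda')$. Indeed
\begin{equation}\label{gamma}
\gamma_i\ge1+w\lambda(\theta'-\theta),\quad\text{with equality when }y_i,y_i'>-1 .
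\end{equation}
Primes will denote the quantities attached to $y'$.

\begin{lemma}\label{lemopp}
If $y$ and $y'$ are opposed with weight $w$, then
\[
L(y)+L(y')\ge\log\bigl[c^nM(w)\bigr]+L(y')\ge2\sum_i\log\gamma_i\ge0 .
\]
\end{lemma}
\begin{proof}
By the Cauchy--Schwarz inequality,
\[
(1+wy_i)(1+\bar wy_i')=\bigl[w(1+y_i)+\bar w\bigr]\bigl[w+\bar w(1+y_i')\bigr]\ge\gamma_i^2/c^2 .\qedhere
\]
\end{proof}

Let $L_\pm(\theta)=\inf_{\lambda>0}L(y^{\theta,\pm\lambda})$. The function $L_+$ is non-increasing, $L_-$ is non-decreasing, and $L_++L_-\ge0$. Moreover $L_+>0>L_-$ to the left of the sample, and $L_->0>L_+$ to its right. We can therefore define
\begin{equation}\label{est}
\wh\theta=\sup\bigl\{\theta:L_+(\theta)\ge L_-(\theta)\bigr\}\in\bigl[\min_iY_i,\max_iY_i\bigr].
\end{equation}
This is measurable, since $\theta$ and $\lambda$ may be restricted to rational values.

\begin{prop}\label{propA}
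Let $n\ge1$, $\epsilon\in(0,1)$ and $\eta=\sqrt{\epsilon^{-2/n}-1}$. The estimator \eqref{est}, which depends only on the sample and on $\epsilon$, satisfies \eqref{acc}. In particular, with probability at least $1-2\epsilon$,
\[
|\wh\theta-m|\le\sqrt{v\bigl(\epsilon^{-2/n}-1\bigr)} .
\]
\end{prop}
\begin{proof}
Let $\theta>m+\eta\sqrt v$ and take $\lambda$ as in \eqref{null}. If $\wh\theta>\theta$, then $L_+(\theta)\ge L_-(\theta)$, so that $L(y^{\theta,\lambda})\ge L_+(\theta)\ge0$. By Lemma \ref{lemmax}, this has probability at most $c^n=\epsilon$. Now let $\theta$ decrease to $m+\eta\sqrt v$. The other side is symmetric.
\end{proof}

As $e^x-1<x/(1-x)$ on $(0,1)$, this is always better than \eqref{catoni}. For $n=100$, the accuracies are as follows.
\begin{center}
\begin{tabular}{l|ccc}
$\epsilon$ & $10^{-2}$ & $10^{-9}$ & $10^{-25}$\\ \hline
Bound \eqref{catoni}, known variance & $0.319$ & $0.841$ & none\\
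Proposition \ref{propA}, unknown variance & $0.311$ & $0.717$ & $1.470$
\end{tabular}
\end{center}

\section{Reaching Student's quantiles}

Let $S_n=S_n(\eta)$ be the probability that a Student variable with $n$ degrees of freedom exceeds $\eta\sqrt n$. Two classical expressions for it are
\begin{equation}\label{student}
S_n=\frac{\int_\rho^1(1-x^2)^{n/2-1}dx}{\int_{-1}^1(1-x^2)^{n/2-1}dx}
=\frac1\pi\int_0^{\pi/2}\Bigl(1+\frac{\eta^2}{\cos^2x}\Bigr)^{-n/2}dx .
\end{equation}
Differentiating $(1-x^2)^{n/2}/(nx)$ shows that the numerator lies between $c^n/[n\rho(1+z^{-2})]$ and $c^n/(n\rho)$. Using also $n\ge z^2$, and monotonicity in $\eta$ for $z\le1/2$, we get
\begin{equation}\label{mills}
S_{n+1}\le cS_n,\qquad S_n\asymp\frac{c^n}{1+z},\qquad
S_n=(1+o(1))\frac{c^n}{\sqrt{2\pi}\,z}.
\end{equation}
Here and below, $C$ and the constants implied by $O(\cdot)$ and $\asymp$ are absolute, and $o(1)$ tends to zero when $z\to\infty$, uniformly in everything else.

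The estimator \eqref{est} is in fact better than Proposition \ref{propA} states.

\begin{prop}\label{propB}
For all $n\ge1$ and $\eta>0$, the estimator \eqref{est} has accuracy $\eta$ at level $CS_n(\eta)$.
\end{prop}

When $\eta$ is small, a constant factor in the level still amounts to about $\eta^{-2}$ observations. A finer estimator removes this loss. Let
\[
n_*(\eta,\epsilon)=\min\{n\ge1:S_n(\eta)\le\epsilon\}.
\]

\begin{prop}\label{propC}
There are absolute constants $\epsilon_0>0$ and $k\in\mathbb N$ with the following property. For every $\eta>0$, $\epsilon\le\epsilon_0$ and $n\ge n_*(\eta,\epsilon)+k$, there is an estimator with accuracy $\eta$ at level $\epsilon$ that depends only on the sample, on $\eta$ and on an independent uniform random variable.
\end{prop}

Both propositions are proved in Section \ref{proofs}.

\section{Lower bounds}

\subsection{When the variance is known}

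We use the two-point distributions that give the optimal exponent in \cite{PZ}, and keep the exact testing error.

\begin{prop}\label{propL}
If a possibly randomized estimator satisfies \eqref{acc} for all distributions of variance $1$, then $\epsilon\ge S_{2\lceil n/2\rceil}(\eta)$. In particular, $n\ge n_*(\eta,\epsilon)-1$.
\end{prop}
\begin{proof}
Let $\eta_1>\eta$. The distributions on $\{\pm\sqrt{1+\eta_1^2}\}$ with means $-\eta_1$ and $\eta_1$ have variance $1$, and the sign of $\wh\theta$ tests one against the other with both errors at most $\epsilon$. Let $l=\lceil n/2\rceil$. The majority of the first $2l-1$ signs is a likelihood ratio test, so it minimizes the sum of the errors. Each of its errors equals
\[
\P\bigl[\mathrm{Bin}(2l-1,p)\ge l\bigr]=\P\bigl[\mathrm{Beta}(l,l)\le p\bigr],\qquad p=\tfrac12\Bigl(1-\eta_1/\sqrt{1+\eta_1^2}\Bigr).
\]
By \eqref{student}, this is $S_{2l}(\eta_1)$. Let $\eta_1$ decrease to $\eta$.
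\end{proof}

\subsection{When the confidence level is moderate}

\begin{prop}\label{propM}
If a possibly randomized estimator satisfies \eqref{acc} for all distributions of finite variance, then $(1+\eta^2)^n\ge\epsilon^{-1}-1$.
\end{prop}
\begin{proof}
The Dirac mass at $0$ shows that on the null sample, $\wh\theta\le0$ with probability at least $1-\epsilon$. For the Bernoulli distribution with parameter $q>\rho^2$, we have $m-\eta\sqrt v>0$. Hence $(1-q)^n(1-\epsilon)\le\epsilon$, and we let $q$ decrease to $\rho^2$.
\end{proof}

For $\epsilon=0.05$ and small $\eta$, this requires $n\ge2.94\,\eta^{-2}$, whereas $n_*\le2.71\,\eta^{-2}$. So Proposition \ref{propC} is false without a restriction on $\epsilon$.

\section{Proofs}\label{proofs}

Unless stated otherwise, we assume that $z\ge z_0$, a large absolute constant. We put $K=5\log z$. Operations on vectors are coordinatewise, and $\|\cdot\|$ is the Euclidean norm.

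\subsection{Nearly extremal samples}

Given $y$, let $\hat t$ be the smallest maximizer of $M$ on $[0,1]$, and let
\begin{gather*}
p=(1+\hat ty)^{-1},\qquad u=1-p,\qquad A=\sum_iu_i^2-z^2,\qquad B=\sum_iu_i^3,\\
s=z\,|\hat t-\tfrac12|+\|u^2-\rho^2\|+|A|/z .
\end{gather*}
We have
\begin{equation}\label{shift}
M\bigl(\hat t(1+\tau)\bigr)=c^{-n}e^L\prod_i(1+\tau u_i).
\end{equation}
We call $y$ \emph{regular} when $|L|\le K$ and $s\le z^{1/100}$. In that case $\hat t=\frac12+o(1)$, so that $\sum u_i=0$, $-2\le u_i<1$, and $|B|=|\sum u_i(u_i^2-\rho^2)|\le2zs$.

\begin{lemma}\label{lemstab}
Let $y$ and $y'$ be opposed with weight $w$, and let $L,L'\le K$. Put $\Sigma=L+L'$ and $\sigma=\sqrt\Sigma+\Sigma+|L-L'|/z$. Then
\[
|w-\tfrac12|\le C\sigma/z,\qquad s+s'\le C\sigma(1+\sigma).
\]
In particular $y$ and $y'$ are regular. If $\sigma\le1$, then also $|A+A'|+|B+B'|\le C\sigma^2$.
\end{lemma}
\begin{proof}
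\emph{Step 1: near equality.} Note that $|L|,|L'|\le K$ and $\sigma\le CK$. The first order conditions at $\hat t$ give $\sum p_i\le n$ and $\sum(1+y_i)p_i\le n$, and the same holds for $y'$. Put $g=\sqrt{pp'}/c$ and $d=wp'+\bar wp$. By the Cauchy--Schwarz inequality,
\[
c^{-2}\le\bigl[w(1+y)p+\bar w(1+y')p'\bigr]\bigl[w/p+\bar w/p'\bigr],
\]
so the first bracket is at least $g^2/d$. Thus $\sum g^2/d\le n$ and $\sum d\le n$, while $\sum\log g^2=-\Sigma$. With $H(x)=x-1-\log x\ge0$, this gives
\[
\sum H(g^2/d)+\sum H(d)+\Bigl(n-\sum d\Bigr)\le\Sigma .
\]
Now $2H(g)\le H(g^2/d)+H(d)$ and $(x-1)^2\le C[H(x)+H(x)^2]$. Therefore $\sum H(g)\le\Sigma/2$ and
\begin{equation}\label{near}
\|g-1\|+\|d-1\|\le C\sigma,\qquad 0\le n-\sum g\le\Sigma,\qquad 0\le n-\sum d\le\Sigma .
\end{equation}

\emph{Step 2: the weight.} By symmetry we may assume in this step that $b=2w-1\ge0$. Then $\sum p'\ge n-2\Sigma$. Write $p=cge^x$ and $p'=cge^{-x}$, so that $d=cg(\cosh x-b\sinh x)$ and
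\[
\sum x=\frac{L'-L}2,\qquad \sum cg\sinh x\le\Sigma,\qquad \sum cg(\cosh x-1)\le2z^2 .
\]
Define $x_0>0$ by $\cosh x_0=1/c$. Let $a=\rho/x_0$, so that $c\le a\le1$ and $a\asymp1/(1+x_0)$. Consider the function
\[
\chi(x)=\frac{c\sinh x-ax}{c\cosh x-1},
\]
extended by continuity at $\pm x_0$. Cauchy's mean value theorem, applied to $x^{-1}\sinh x$ and $\cosh x$, gives $\chi(x)/x=(\zeta\coth\zeta-1)/\zeta^2\asymp1/(1+\zeta)$ for some $\zeta$ between $|x|$ and $x_0$. Hence $\chi(x)\sinh x\ge0$ and $|\chi(x)|\le C(\rho+|ax|)$. Moreover $\chi(x)\sinh x\ge(\cosh x-1)/C$ when $|x|\ge x_0/2$.

We claim that $\|ax\|\le Cz$, and consequently $\|\chi(x)\|\le Cz$. Since $a^2x^2\le\rho^2+2c(\cosh x-1)$, the indices where $g_i\ge1/2$ contribute $O(z^2)$ to $\|ax\|^2$. There are $O(K)$ other indices. For each of them $g_i\ge e^{-K-1}$, whence $|x_i|\le x_0+CK$ and $|ax_i|\le CK$. This proves the claim.

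Summing the identity $g(c\sinh x-ax)=\chi(x)(d-g+b\,cg\sinh x)$ and using \eqref{near}, we obtain
\begin{multline*}
b\sum cg\,\chi(x)\sinh x\\
=\sum cg\sinh x-a\sum x-\sum(g-1)ax-\sum\chi(x)(d-g)\le C\sigma z .
\end{multline*}
On the other hand,
\begin{align*}
2\sum cg(\cosh x-1)&\ge\sum cg(e^{-x}-1+x)\\
&=\sum p'-c\sum g+c\sum gx\ge n(1-c)-CKz .
\end{align*}
The indices where $|x_i|<x_0/2$ contribute at most $n(1-c)/2$ to the left-hand side, and $n(1-c)\ge z^2/2$. So $\sum cg\,\chi(x)\sinh x\ge z^2/C$, and $b\le C\sigma/z$.

\emph{Step 3: the sample.} Now $w\in[1/3,2/3]$, so $\sum u$ and $\sum u'$ lie in $[0,3\Sigma]$. We have
\[
\bar wu+wu'=1-d,\qquad uu'=c^2g^2-1+u+u' .
\]
The second identity gives $\sum uu'=-z^2+O(\sigma^2)$. Taking the scalar product of the first with $u$ then gives $\|u\|^2=z^2+O(\sigma z)$. The first identity now also gives $\|u+u'\|\le C\sigma$. Next
\[
u^2-\rho^2=-p(u+u')-c^2(g^2-1),
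\]
where $p_i\le3d_i$ and $g_i$ are $O(1+\sigma)$. So $\|u^2-\rho^2\|\le C\sigma(1+\sigma)$.

As $u\ne0$, we have $\hat t>0$ and can write $w=\hat t(1+\tau)$. By \eqref{shift} and Lemma \ref{lemopp}, $\sum\log(1+\tau u)\ge-\Sigma$. By optimality of $\hat t$, $\tau\sum u\le0$. Hence $\sum H(1+\tau u)\le\Sigma$, so that $|\tau|\,\|u\|\le C\sigma$ and $|\hat t-w|\le C\sigma/z$. This proves the bound on $s$, and $s'$ is treated in the same way.

Finally $A+A'=\|u+u'\|^2-2\sum uu'-2z^2$. Since $\sum(u+u')=0$, we also have
\[
B+B'=\sum(u+u')\Bigl[\tfrac32(u^2-\rho^2)+\tfrac32(u'^2-\rho^2)-\tfrac12(u+u')^2\Bigr].
\]
Both are $O(\sigma^2)$ when $\sigma\le1$.
\end{proof}

\subsection{Proof of Proposition \ref{propB}}

Let $J=\int_0^1M$. For a set $I$ of at most two indices, let $t_I$ be the mean of the probability density $M_I/J_I$ on $[0,1]$. For $i\notin I$,
\begin{equation}\label{loo}
J_I=J_{I\cup\{i\}}\bigl(1+t_{I\cup\{i\}}y_i\bigr).
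\end{equation}
If $y$ is regular and $|\tau|\le z^{-1/2}$, then
\[
\sum_{i\notin I}\log(1+\tau u_i)=-(1+o(1))z^2\tau^2/2+o(1).
\]
By concavity, larger values of $|\tau|$ contribute negligibly to $J_I$. So, by \eqref{shift}, the density $M_I/J_I$ concentrates at $1/2$, and
\begin{equation}\label{crude}
t_I=\tfrac12+o(1),\qquad J_I=(1+o(1))\frac{\sqrt{2\pi}}{2z}\,c^{-n}e^L\prod_{i\in I}p_i .
\end{equation}

\begin{lemma}\label{lemac}
Let the $y_i\ge-1$ be independent with $\E y_i\le0$. Let $|I|\le1$, $j>0$ and $0<r\le1$. Conditionally on $(y_i)_{i\in I}$, the event
\[
y\text{ is regular},\qquad j\le J_I\le(1+r)j,\qquad \sum_i|u_i|\min(|u_i|,r)\ge z^2/4
\]
has probability at most $Cr/(jz^2)$. The event $\{y\text{ is regular},\ J_I\ge j\}$ has conditional probability at most $C/(jz^2)$.
\end{lemma}
\begin{proof}
We write the proof for $I=\varnothing$. Otherwise the same argument is applied to $(y_i)_{i\notin I}$. For $h>0$, the variable
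\[
E_h=1+\sum_iy_iJ_i\one\{J_i<h\}=M(1)-\sum_iy_iJ_i\one\{J_i\ge h\}
\]
has expectation at most $1$. By \eqref{loo}, $J-J_i$ has the sign of $y_i$. Using the first expression when $h\le J$ and the second when $h>J$, we get
\[
E_h\ge\sum_i|y_i|J_i\,\one\{h\text{ is strictly between }J_i\text{ and }J\}\ge0 .
\]
On the first event of the lemma, \eqref{loo} and \eqref{crude} show that $|y_i|J_i\asymp|J-J_i|\asymp j|u_i|$. The integral of $E_h$ over $[(1-r)j,(1+2r)j]$ is then at least $j^2z^2/C$, whereas its expectation is at most $3rj$. This proves the first assertion. When $r=1$ the third condition follows from regularity, and summing over $j,2j,4j,\dots$ proves the second.
\end{proof}

We can now prove Proposition \ref{propB}. For $z\le z_0$ it follows from Proposition \ref{propA} and \eqref{mills}. For $z>z_0$, take $\theta$ and $y=y^{\theta,\lambda}$ as in the proof of Proposition \ref{propA}. If $\wh\theta>\theta$, then $L(y)\ge\max\{0,L_-(\theta)\}$. The event $L(y)\ge K$ has probability at most $c^nz^{-5}$. Outside it, $y$ is opposed to some $y'$ with $L(y')<K$. Then $y$ is regular by Lemma \ref{lemstab}, and $J\ge c^{-n}/(Cz)$ by \eqref{crude}. By Lemma \ref{lemac}, this has probability at most $Cc^n/z\le CS_n$. We conclude as before. \qed

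\subsection{A family of tests}

The rest of this section proves Proposition \ref{propC}. We will use absolute constants $s_0,\delta,C_1,\rho_0,C_2,z_0$, chosen in this order. The constants $s_0,\delta,\rho_0$ are small, the others are large, and $C_1\rho_0^2\le1$. Until Section \ref{end}, we assume that $\rho\le\rho_0$.

The idea is to lower each $y_i$ by a small penalty, which vanishes on the two-point distributions of Proposition \ref{propL}. The slack in Lemma \ref{lemopp} pays for the penalty, and the resulting gain in expectation pays for the error terms. Let $\kappa=z^{-1/10}$ and
\[
\bar y=\min(y,15),\qquad \xi=\frac{\bar y}{2+\bar y},\qquad \omega=(\xi^2-\rho^2)^2,\qquad x=\bar y-\kappa\omega .
\]
From now on $M,J,L,\hat t,p,u,A,B,s$ refer to $\bar y$, unless stated otherwise. If $\bar y$ is regular or $s\le1$, then $|\xi_i-u_i|\le C|u_i|s/z$. Hence
\begin{equation}\label{omega}
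\sum_i\omega_i\le Cs^2,\qquad \kappa\sum_i\omega_i=o(1),\qquad \sum_i\xi_i^2=(1+o(1))z^2 .
\end{equation}

For an integer $W\ge1$, let $\nu_W=(zW)^{-4}$ and
\[
\beta_*=\frac{S_{n+2}}{1-S_{n+2}},\qquad \beta=\beta_*e^{C_1(\rho^2+\nu_W)},\qquad \alpha=\frac\beta{1+\beta}\asymp\frac{c^n}z .
\]
Let $N(t)=\prod_i(1+tx_i)_+$ and
\[
F=\int_0^WN,\qquad G=\int_{-\infty}^0N\in(0,\infty],\qquad R=\beta F/G .
\]
Our basic statistic, and the error made where a factor of $N$ vanishes, are
\begin{gather*}
\varphi=\frac1{1+\beta}\Bigl[\beta+\sum_ix_i\min(\beta F_i,G_i)\Bigr],\\
D=\sum_i|x_i|\int_0^W\one\{1+tx_i\le0\}N_i(t)\,dt .
\end{gather*}

\begin{lemma}\label{lemcert}
We have $F/G\ge N(t)-1$ for $0\le t\le1$, and likewise with a factor left out. If all the $G_i$ are finite, then
\begin{equation}\label{rej}
\varphi\ge1-\frac1{1+\beta}\sum_{x_i>0}x_iG_i(1-R_i)_+ .
\end{equation}
In all cases, with $Q=\min(1,1/R)$,
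\begin{equation}\label{accept}
\varphi+\frac D{N(1/2)}\ge\frac1{1+\beta}\sum_{x_i<0}|x_i|\bigl(Q\beta F_i-G_i\bigr)_+\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
The function $N$ is log-concave and $N(0)=1$. If $N(t)=e^{qt}>1$, it follows that $F\ge(N(t)-1)/q$ and $G\le1/q$. This proves the first claim.

Integrating the derivative $\sum_ix_i\one\{1+tx_i>0\}N_i(t)$ of $N$ gives $\sum x_iF_i\ge-1-D$. It also gives $\sum x_iG_i\ge1$ when the $G_i$ are finite, and this implies \eqref{rej}.

The ratio $R$ is non-decreasing in each $x_i$, and equals $R_i$ when $x_i=0$. So all the terms of the last sum in
\[
(1+\beta)\varphi=\beta+\beta Q\sum_ix_iF_i+\sum_ix_i\beta F_i(Q_i-Q)
\]
are non-negative. Those with $x_i<0$ are at least $|x_i|(Q\beta F_i-G_i)$. The first two terms add up to at least $-\beta QD$. Finally $N(1/2)\le1+R/\beta\le1/(\alpha Q)$, and \eqref{accept} follows.
\end{proof}

Let $\mathcal E_i$ be the event that $\bar y$ is regular, $s\le s_0$, $10\rho\le y_i\le1$ and $|L|+s\le C_2y_i$. Define the non-negative functions
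\begin{align*}
\Phi_0(y)&=\one\{L(y)\ge K\}+\one\{\bar y\text{ regular}\},\\
\Phi_W(y)&=\varphi+\frac D{N(1/2)}+C_2\sum_i\omega_i\one\{L(y)\ge K\}\\
&\qquad+\frac{C_2}{z^2}\sum_i\Bigl[\omega_i\one\{\bar y\text{ regular},\,L(\bar y)\ge0\}+y_i^3\one\{\mathcal E_i\}\Bigr],\qquad W\ge1 .
\end{align*}
Our test is $\phi=\min\{1,\inf_{W\ge0}\Phi_W\}$. We will show that it rejects at least one of two opposed hypotheses, and then bound its level.

\subsection{A second order expansion}

\begin{lemma}\label{lemfine}
Assume that $s\le s_0$, and put $\Delta=\kappa s^2+\rho^2+\nu_W$. Then $|y_i|\le1/2$ for all $i$, so that $\bar y=y$, and
\begin{align}
\log R&=C_1(\rho^2+\nu_W)+L+q_2A+q_3B+O(\Delta),\label{f1}\\
\log(R/R_i)&=t_*x_i\bigl[1+O(|x_i|+s/z+\Delta)\bigr],\label{f2}\\
G_i&=G_*\bigl[1+O(|x_i|+s/z+\Delta)\bigr],\label{f3}\\
\log J&=\log J_*+L+O(s+\rho).\label{f4}
\end{align}
The numbers $q_2,q_3=O(z^{-2})$, $t_*\asymp1$, $G_*\asymp z^{-2}$ and $J_*\asymp c^{-n}/z$ depend only on $n$ and $\eta$. The implied constants do not depend on $C_1$ or $C_2$.
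\end{lemma}
\begin{proof}
We have $|u_i|\le\rho+\sqrt s$, which gives the first claim. Let $T=(s+\rho)^{-1/4}$. For $s_0$ small and $\rho_0\le s_0$, we have $T\ge10$ and $T|u_i|\le1/4$. Write $t=\hat t(1+\tau)$ and $f(\tau)=(1-\rho^2\tau^2)_+^{n/2}$. For $|\tau|\le T$, we sum the identity
\[
\frac u{1+\tau u}=\frac{u-\tau\rho^2}{1-\rho^2\tau^2}-\frac{\tau(1-\tau u)(u^2-\rho^2)}{(1-\rho^2\tau^2)^2}-\frac{\tau^3(u^2-\rho^2)^2}{(1-\rho^2\tau^2)^2(1+\tau u)} .
\]
As $\sum u_i=0$, it shows that the derivative of $\log[M(t)/f(\tau)]$ with respect to $\tau$ is
\[
\Psi(\tau)=\frac{-\tau A+\tau^2B}{(1-\rho^2\tau^2)^2}+O(|\tau|^3s^2)=O\bigl(zs|\tau|(1+|\tau|)\bigr)=O(z|\tau|).
\]
We integrate from $\tau=0$ or from $\tau=-1$, and pass from $M$ to $N$ using \eqref{omega}. This gives
\begin{align*}
N(t)&=c^{-n}e^Lf(\tau)\exp\Bigl\{\int_0^\tau\Psi+O(\kappa s^2|t|)\Bigr\}\\
&=c^{-n}f(\tau)\exp\Bigl\{\int_{-1}^\tau\Psi+O(\kappa s^2|t|)\Bigr\}.
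\end{align*}
We use the first form for $\tau\ge-1$, where $f(\tau)\le e^{-z^2\tau^2/2}$ and $\int f\asymp1/z$. We use the second for $\tau\le-1$, where $c^{-n}f(\tau)\le e^{-z^2(\tau^2-1)/2}$ and $\int c^{-n}f\asymp z^{-2}$. In both cases the integral of $\Psi$ is $O(1/z)$ times the Gaussian exponent.

The functions $N$, $N_i$ and $f$ are log-concave. So the range $|\tau|>T$ contributes to their integrals, and to their first moments, a relative amount at most $e^{-z^2T^2/C}\le z^{-2}(s+\rho)^2\le C\Delta$. The range $t>W$ contributes at most $e^{-z^2W^2/C}\le\nu_W$.

On each of the two half-lines, consider the probability density proportional to $f$, and let $Z$ be the expression between braces. Under this density $|\tau|$, respectively $|\tau+1|$, is of order $z^{-1}$, respectively $z^{-2}$. Therefore $\E Z$ is a fixed linear form in $(A,B)$ with coefficients $O(z^{-2})$, up to an error $O(\Delta)$. Also $\E[Z^2e^{|Z|}]=O(s^2/z^2+\kappa^2s^4)=O(\Delta)$. Since $|e^Z-1-Z|\le Z^2e^{|Z|}$, we obtain
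\[
F=\hat t\,c^{-n}e^{L+\Lambda_1+O(\Delta)}\int_{-1}^\infty f,\qquad
G=\hat t\,c^{-n}e^{\Lambda_2+O(\Delta)}\int_{-\infty}^{-1}f,
\]
where $\Lambda_1,\Lambda_2=O(s/z)$ are these linear forms. By \eqref{student}, the ratio of the two integrals of $f$ is $1/\beta_*$. This proves \eqref{f1}.

The same estimates show that the barycentres of $N$ on $[0,W]$ and on $(-\infty,0]$ are $t_1+O(s/z+\Delta)$ and $t_2+O(s/z+\Delta)$. Here $t_1=\frac12+o(1)$ and $t_2=o(1)$ are the means of $(1+\tau)/2$ under the two densities. Now $|N-N_i|\le|tx_i|N_i$ everywhere, and $N-N_i=tx_iN[1+O(|tx_i|)]$ for $|\tau|\le T$. This gives \eqref{f2} with $t_*=t_1-t_2$, and \eqref{f3} with $G_*=\frac12c^{-n}\int_{-\infty}^{-1}f$.

Lastly, $J$ is the integral of $M$ over $-1\le\tau\le1+O(s/z)$. This gives \eqref{f4} with $J_*=\frac12c^{-n}\int_{-1}^1f$.
\end{proof}

\subsection{One of two opposed hypotheses is rejected}

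\begin{lemma}\label{lemcomp}
If $\theta\le\theta'$ and $\lambda,\lambda'>0$, then $\phi(y^{\theta,\lambda})+\phi(y^{\theta',-\lambda'})\ge1$.
\end{lemma}
\begin{proof}
Call these vectors $y$ and $y'$. We have to show that $\Phi_W(y)+\Phi_{W'}(y')\ge1$ for all $W,W'\ge0$. The roles of $y$ and $y'$ are symmetric in the argument.

\emph{Case 1: $L(y)\ge K$.} We have $\Phi_W(y)\ge1$ if $W=0$ or $\sum\omega_i\ge1/C_2$. Otherwise all the $|y_i|$ are at most $1/2$, and $N_i(\hat t)\ge M(\hat t)/C\ge c^{-n}z^5/C$. By Lemma \ref{lemcert}, all the $R_i$ are then at least $1$, and $\varphi\ge1$.

We may now assume that $L(y),L(y')<K$. Then $w\in[1/3,2/3]$ by Lemma \ref{lemstab}, so $\bar y$ and $\bar y'$ are still opposed. By the same lemma they are regular. We may therefore assume that $W,W'\ge1$. From here on $L,L',\Sigma,\sigma$ refer to $\bar y$ and $\bar y'$.

\emph{Case 2: $L\ge\delta$.} By \eqref{omega} and the concentration of $M_i/J_i$ at $1/2$, we have $F_i\ge(1-o(1))J_i$. Moreover
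\[
\hat t\sum_j\bar y_j=\sum_j\frac{u_j}{1-u_j}\ge z^2+A+B .
\]
As $N_i(t)\le\exp(t\sum_{j\ne i}x_j)$, it follows that $G_i\le(1+o(1))/(2z^2)$. With \eqref{mills} and \eqref{crude}, this yields $R_i\ge(1-o(1))c^2e^Lp_i$. If $\rho_0$ is small enough given $\delta$, then $R_i<1$ forces $\bar y_i\ge\delta/2$, and hence $\omega_i\ge\delta^4/C$. By \eqref{rej}, $1-\varphi\le C\delta^{-4}z^{-2}\sum\omega_i$. So $\Phi_W(y)\ge1$.

\emph{Case 3: $L,L'<\delta$.} Then $|L|,|L'|\le\delta$, and $s+s'\le C\sigma\le s_0$ for $\delta$ small enough. Lemma \ref{lemfine} applies on both sides. In this case the constants $C$ do not depend on $C_1$ or $C_2$. Put
\[
\ell=\log R,\quad \ell'=\log R',\quad \Theta=|L-L'|,\quad h=\Sigma+C_1(\rho^2+\nu_W+\nu_{W'}),
\]
and assume by symmetry that $\ell\ge\ell'$. Note that $\sigma^2\le C(\Sigma+\Theta^2/z^2)$.

We add the two expansions \eqref{f1}. The first order terms cancel, by the last assertion of Lemma \ref{lemstab}. For $C_1$ large we get
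\begin{equation}\label{sum}
\ell+\ell'\ge h/2-C\Theta^2/z^2 .
\end{equation}
Subtracting the two expansions gives $\Theta\le\ell-\ell'+C(h+\sqrt\Sigma/z+\Theta/z^2)$. On the other hand, \eqref{sum} gives $(\ell-\ell')+h/2\le2\ell+C\Theta/z^2$. Hence
\begin{equation}\label{theta}
\Theta\le C\bigl(\ell_++\sqrt\Sigma/z\bigr).
\end{equation}
So \eqref{sum} becomes $\ell+\ell'\ge h/3-\ell_+^2$. This implies that $\ell>0$ and that, with $X=\max(0,-\ell')$,
\begin{equation}\label{gap}
\ell\ge X+h/6-\ell^2 .
\end{equation}

Let us put
\[
a_i=\log\frac R{R_i},\quad b_i=\frac{x_iG_i}{1+\beta},\qquad
a_i'=\log\frac{R_i'}{R'},\quad b_i'=\frac{-x_i'G_i'}{1+\beta'},
\]
and $I=\{i:a_i>\ell\}$. Since $1-e^{-t}\le t\le e^t-1$, inequalities \eqref{rej} and \eqref{accept} give
\begin{equation}\label{two}
1-\varphi\le\sum_{i\in I}b_i(a_i-\ell),\qquad
\Phi_{W'}(y')\ge\sum_{i\in I}(b_i')_+(a_i'-X)_+ .
\end{equation}
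We compare these sums term by term. Let $i\in I$. Then $x_i>0$, and $\ell\le Cy_i$ by \eqref{f2}. So $h\le Cy_i$ by \eqref{gap}, and $\sigma^2\le C(\Sigma+y_i^2)$ by \eqref{theta}.

By \eqref{gamma} the $\gamma_j$ are all equal, and by Lemma \ref{lemopp} their value lies between $1$ and $e^{\Sigma/(2n)}\le1+\rho^2$. As $|w-\frac12|\le C\sigma/z$, we deduce that
\[
y_i'=-y_i+O\bigl(y_i^2+\rho^2+y_i\sigma/z\bigr).
\]
We also have $x_i=y_i+O(y_i^4+\rho^4)$, and likewise for $x_i'$. Furthermore $1+\beta$ and $1+\beta'$ equal $(1+\beta_*)(1+O(h))$, and $\Delta,\Delta'\le Cy_i$. Put $\Gamma=t_*(1+\beta_*)/G_*\asymp z^2$. By \eqref{f2} and \eqref{f3}, the four numbers $a_i,a_i',\Gamma b_i,\Gamma b_i'$ all equal $t_*y_i+O(y_i^2+\rho^2+y_i\sigma/z)$. They are therefore pairwise within
\[
e_i=C\bigl(y_i^2+\rho^2+\Sigma/z^2\bigr)
\]
of each other. This implies
\begin{equation}\label{term}
b_i(a_i-X-3e_i)_+\le(b_i')_+(a_i'-X)_+ .
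\end{equation}
Indeed, if $t=a_i-X-3e_i>0$, then $\Gamma b_i\ge t+2e_i$, so that
\[
\Gamma b_i'(a_i'-X)\ge(\Gamma b_i-e_i)(t+2e_i)\ge\Gamma b_it .
\]

By \eqref{gap}, for $C_1$ large,
\[
a_i-\ell\le(a_i-X-3e_i)_++(Cy_i^2-h/7)_+ .
\]
Suppose that the last term is not zero, so that $h\le Cy_i^2$. Then $y_i\ge10\rho$ for $C_1$ large, and $|L|+s\le\Sigma+\Theta+C\sigma\le Cy_i$. Thus $\mathcal E_i$ holds. Since $b_i\le Cy_i/z^2$, inequalities \eqref{two} and \eqref{term} give
\[
1-\varphi\le\Phi_{W'}(y')+Cz^{-2}\sum_iy_i^3\one\{\mathcal E_i\}.
\]
Taking $C_2$ large ends the proof.
\end{proof}

\subsection{The level of the test}

All the constants except $z_0$ are now fixed, and $C$ may depend on them.

\begin{lemma}\label{lemlevel}
If the $y_i\ge-1$ are i.i.d.\ with $\E y_i\le0$, then $\E\phi(y)\le e^{2C_1\rho^2}S_{n+2}$.
\end{lemma}
\begin{proof}
It is enough to find one $W$, depending on the distribution, for which $\E\Phi_W$ satisfies this bound. Let
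\[
\mu=-n\E x_1,\qquad V=n\E\bigl[(1+\bar y_1/2)\xi_1^2\bigr]=n\E\bigl[\bar y_1/2-\xi_1\bigr].
\]
We have $\mu\ge\kappa n\E\omega_1+n\E(y_1-15)_+$. Since $\omega_1\le1$, it follows that
\begin{equation}\label{budget}
n\E\bigl[\omega_1(1+(y_1)_+)\bigr]\le16\mu/\kappa .
\end{equation}

\emph{First case: $\mu\ge z^{3/2}$ or $|V-z^2|\ge z^2/10$.} When $\bar y$ is regular, \eqref{shift} and \eqref{omega} give $M(1/2)\ge N(1/2)\ge c^{-n}e^{-z}$ and $\|\xi\|^2=(1+o(1))z^2$. On the other hand,
\[
\E N(1/2)\le e^{-\mu/2},\qquad \E\bigl[M(1/2)e^{q\|\xi\|^2}\bigr]\le\exp\bigl[(e^q-1)V\bigr]\quad(q\in\mathbb R).
\]
We apply Markov's inequality to the first bound if $\mu\ge z^{3/2}$, and otherwise to the second, with $q=1/20$ if $V<z^2$ and $q=-1/20$ if $V>z^2$. It shows that $\bar y$ is regular with probability at most $c^ne^{-z}$. With Lemma \ref{lemmax}, we get $\E\Phi_0\le2c^nz^{-5}\le S_{n+2}$.

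\emph{Second case: $\mu<z^{3/2}$ and $|V-z^2|<z^2/10$.} Let $\Lambda=\mu/\kappa+\rho^2$ and $W=\lceil\Lambda^{-1/4}\rceil$. Then
\[
\nu_W\le\Lambda z^{-4},\qquad W\rho\le2\sqrt{\rho_0},\qquad W^3\Lambda\le Cz^{8/5}.
\]
We have $n\E x_1^2\le Cz^2$. So, with probability at least $1/2$, both $\sum_{i\ge2}x_i^2\le Cz^2$ and $|\sum_{i\ge2}x_i|\le Cz^{3/2}$. In that case $N_1(t)\ge1/2$ for $|t|\le z^{-3/2}/C$. By independence,
\begin{equation}\label{gain}
\E\varphi=\alpha-\frac{\mu\,\E\min(\beta F_1,G_1)}{1+\beta}\le\alpha\bigl(1-\mu z^{-3/2}/C\bigr).
\end{equation}
We now show that each of the four other terms of $\Phi_W$ has expectation at most $C\alpha z^{-2}\mu/\kappa$.

\emph{(a)} Conditionally on $y_i$, Lemma \ref{lemmax} shows that $L(y)\ge K$ has probability at most $c^nz^{-5}(1+(y_i)_+)$. We conclude by \eqref{budget}.

\emph{(b)} If $\bar y$ is regular and $L\ge0$, then $J_i\ge c^{-n}/(Cz)$, by \eqref{crude} and $p_i\ge1/16$. By Lemma \ref{lemac}, this has probability at most $C\alpha$ conditionally on $y_i$. We conclude by \eqref{budget}.

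\emph{(c)} On $\mathcal E_i$, put $r=y_i$. By \eqref{loo} and \eqref{f4}, $|\log(J_i/J_*)|\le Cr$. So $J_i$ lies in one of a bounded number of intervals $[j,(1+r)j]$, which depend only on $r$ and have $j\asymp c^{-n}/z$. Since $r\ge10\rho$,
\[
\sum_lu_l^2\one\{|u_l|>r\}\le2s^2/r^2\le C .
\]
The third condition of Lemma \ref{lemac} therefore holds, and $\P(\mathcal E_i\mid y_i)\le C\alpha y_i$. As $y_i^4\le C\omega_i$ when $10\rho\le y_i\le1$, we conclude by \eqref{budget}.

\emph{(d)} Suppose that $0\le t\le W$ and $1+tx_1\le0$. Then $t\ge1/(1+\kappa)\ge0.99$, and $|x_1|\ge1/W$ is a large multiple of $\rho$. So $\omega_1\ge x_1^4/C$, and $|x_1|\le t^3x_1^4\le Ct^3\omega_1$. Consequently, for $0.99\le t\le W$,
\[
\psi(t):=\E\frac{(1+tx_1)_+}{1+x_1/2}\le1+(2t-1)\E\xi_1+Ct^4\E\omega_1 .
\]
Now $n\E\xi_1\le-V\le-0.9z^2$ and $nt^3\E\omega_1\le Cz^{8/5}$. Hence $\psi(t)^{n-1}\le e^{-0.8tz^2}$, and
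\[
\E\frac D{N(1/2)}\le Cn\,\E\omega_1\int_{0.99}^\infty t^3e^{-0.8tz^2}dt\le C\frac\mu\kappa\,e^{-0.7z^2}.
\]
This is enough, because $\alpha\ge e^{-0.6z^2}$.

Together with \eqref{gain}, these bounds give
\[
\E\Phi_W\le\alpha\exp\bigl(-\mu z^{-3/2}/C+C\mu z^{-19/10}\bigr).
\]
Since $\alpha\le S_{n+2}\exp[C_1(2\rho^2+\mu z^{-3})]$, the lemma follows for $z_0$ large.
\end{proof}

\subsection{End of the proof of Proposition \ref{propC}}\label{end}

Let $n\ge n_*(\eta,\epsilon)+k$. By \eqref{mills}, $S_n\le c^k\epsilon\le e^{-k\rho^2/2}\epsilon$. If $\rho>\rho_0$, Proposition \ref{propB} gives the result for $k$ large enough, whatever the value of $z$.

If $\rho\le\rho_0$, then $c^n\ge e^{-z^2}$. By \eqref{mills}, the inequality $S_n\le\epsilon_0$ forces $z\ge z_0$ when $\epsilon_0$ is small enough. Let $U$ be uniform on $(0,1)$ and independent of the sample, and define
\[
\widetilde\theta=\inf\bigl\{\theta\in\mathbb Q:\ \phi(y^{\theta,\lambda})<U\text{ for some rational }\lambda>0\bigr\}.
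\]
Since $\phi(-1,\dots,-1)=0$, Lemma \ref{lemcomp} shows that $\widetilde\theta\in[\min_iY_i,\max_iY_i]$.

Let $\theta>m+\eta\sqrt v$ be rational, and take $\lambda$ as in \eqref{null}. The event $\widetilde\theta>\theta$ implies $\phi(y^{\theta,\lambda})\ge U$. Let $\theta'<m-\eta\sqrt v$, and take $-\lambda'$ as in \eqref{null}. By Lemma \ref{lemcomp}, the event $\widetilde\theta<\theta'$ implies $\phi(y^{\theta',-\lambda'})>1-U$. By Lemma \ref{lemlevel}, each of these two events has probability at most $e^{2C_1\rho^2}S_n$, which is at most $\epsilon$ when $k\ge4C_1$. Letting $\theta$ and $\theta'$ tend to $m\pm\eta\sqrt v$ ends the proof. \qed

\section{Independent samples with different distributions}

Like Catoni's bound, Proposition \ref{propA} remains true for an independent sample that is not identically distributed, with
\[
m=\frac1n\sum_i\E Y_i,\qquad v=\frac1n\sum_i\E(Y_i-m)^2 .
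\]
Indeed, \eqref{null} now reads $\sum_i\mu_i\le0$, where $\mu_i=\E y_i^{\theta,\lambda}$, and Lemma \ref{lemmax} holds under this weaker condition, as shown in \cite{MRSWW}. To see it here, replace each factor of $M$ by $(1+ty_i)/(1+t\mu_i)$, or by $1$ if $\mu_i=-1$. This can only increase $M$. The new factors have centered derivatives $(y_i-\mu_i)/(1+t\mu_i)^2$ and equal $1$ when $y_i=\mu_i$, so the same proof applies.

\section{Conclusion}

With no knowledge of the variance and no restriction on $n$ or $\epsilon$, the mean can be estimated with accuracy $\sqrt{\epsilon^{-2/n}-1}$. For $\epsilon\le\epsilon_0$ and every $\eta>0$, the number of observations needed for accuracy $\eta$ lies between $n_*(\eta,\epsilon)-1$ and $n_*(\eta,\epsilon)+k$, whether or not the variance is known.

Some questions remain open. Unlike the bound of Proposition \ref{propA}, the constants $k$ and $\epsilon_0$ are not numerically useful as they come out of the proof. Proposition \ref{propM} shows that $\epsilon_0<0.05$, but we have not found the largest admissible value. We have not proved that the lower bound of Proposition \ref{propL} is attained exactly when the variance is unknown. Lastly, we have not studied the computational cost of the two estimators.

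\end{document}
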